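# Hilbert's thirteenth problem for continuously differentiable superpositions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth function of three variables which is a finite superposition of $C^1$ functions of two variables satisfies an algebraic differential equation on some open set. The same holds for a smooth function of two variables which is a superposition of $C^1$ functions of one variable and addition. Hence there are explicit analytic functions with no such representation, even locally. This proves both parts of Kolmogorov's conjecture on smooth superpositions.

## 1. Introduction

Kolmogorov [10] and Arnol'd [1] showed that every continuous function on a cube is a superposition of continuous functions of two variables. In Kolmogorov's final form, functions of one variable and addition suffice. Fridman [4] made the inner functions Lipschitz, and Feng and Gartside [3] determined the spaces on which finitely many inner functions suffice. A central remaining question is whether Hilbert's expectation, that some analytic functions really depend on three variables, becomes true once the constituents are continuously differentiable. The following conjecture is attributed to Kolmogorov; see the surveys [14, 15] for the history.

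> There is an analytic function of three variables that is not a superposition of $C^1$ functions of two variables. There is an analytic function of two variables that is not a superposition of $C^1$ functions of one variable and addition.

The best previous results are of three kinds.

* **Very smooth constituents.** Hilbert [8] proved the first assertion for analytic constituents. Ostrowski [11] proved that $\sum_{n\ge1}x^n/n^s$ satisfies no algebraic partial differential equation, which gives the second assertion for analytic constituents. The underlying count of Taylor coefficients needs more derivatives as the superposition grows.
* **Rough target functions.** Vitushkin [12] proved that if $n/p>m/q$ and $q\ge1$, then some $C^p$ function of $n$ variables is not a superposition of $C^q$ functions of $m$ variables. This says nothing about $C^\infty$ or analytic targets.
* **Fixed inner functions.** Vitushkin and Henkin [13, 7, 16] proved that for fixed continuous $p_i(x,y)$ and fixed $C^1$ functions $q_i(x,y)$, some analytic function is not of the form $\sum p_i\,g_i(q_i)$ with continuous $g_i$. Fridman [5] proved that for fixed $C^2$ maps $\Phi_i:[0,1]^3\to\mathbb R^2$, the sums $\sum g_i\circ\Phi_i$ are nowhere dense in $L^2$.

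To my knowledge, the conjecture was open even with $C^1$ replaced by $C^k$ for any fixed finite $k$.

A *superposition* on an open set is a function obtained from the coordinates by finitely many substitutions into functions of the permitted kind. Each of these is defined on an open set containing the range of its arguments. There is no bound on depth or size, and all constituents may depend on the function represented. An *algebraic differential equation* (ADE) for $f$ is an identity $P\big(x,(\partial^\alpha f(x))_\alpha\big)=0$, where $P$ is a nonzero real polynomial in finitely many variables.

**Theorem 1.** *Let $f$ be $C^\infty$ on a nonempty open set $\Omega$. Suppose that either*

(a) *$\Omega\subset\mathbb R^3$ and $f$ is a superposition of $C^1$ functions of two variables, or*

(b) *$\Omega\subset\mathbb R^2$ and $f$ is a superposition of $C^1$ functions of one variable and addition.*

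*Then $f$ satisfies an ADE on some nonempty open subset of $\Omega$.*

**Corollary 2.** *Put $d_n=n!\,(1+n+2^n)$. The entire function*
$$f_*(x_1,x_2,x_3)=\sum_{n\ge1}\frac{\big(x_1x_2^{\,n}x_3^{\,2^n}\big)^{n!}}{d_n!}$$
*is not a superposition of $C^1$ functions of two variables on any nonempty open set. The same holds for a residual set of real entire functions of three variables. The polylogarithm $\sum_{n\ge1} x^n/n^s$ is not a superposition of $C^1$ functions of one variable and addition on any nonempty open subset of $(-1,1)\times\mathbb R$.*

Differentiating a $C^1$ superposition produces functions that are merely continuous. The next theorem allows us to differentiate again, and its proof occupies most of the paper.

**Theorem 3.** *Let $\Omega\subset\mathbb R^3$ be nonempty and open, and let $\pi_1,\dots,\pi_d:\Omega\to\mathbb R^2$ be $C^1$ submersions. Let $Q(z,Y_1,\dots,Y_d)$ be a vector of polynomials in $Y_j\in\mathbb R^{n_j}$ with coefficients in $C^1(\Omega)$. Let $U_j\subset\mathbb R^{n_j}$ be open. Suppose that*
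$$Q\big(z,f_1(\pi_1z),\dots,f_d(\pi_dz)\big)=0 \tag{1}$$
*has a continuous solution $f_j:\pi_j(\Omega)\to U_j$. Then on some nonempty open $V\subset\Omega$ it has a $C^1$ solution $\tilde f_j:\pi_j(V)\to U_j$.*

The given solution need not be differentiable anywhere. For example, the equation $f_1(x_1,x_2)=f_2(x_1,x_3)$ is solved by any continuous function of the shared variable $x_1$. We show that, after algebraic preparation, shared variables are the only source of roughness.

Section 2 deduces Theorem 1 and Corollary 2. Section 3 makes the system nondegenerate. Section 4 finds a compact domain on which the unknowns control one another. Sections 5 and 6 identify and remove the freedom due to shared variables. Section 7 proves that the resulting solution is $C^1$.

Several ingredients have precedents. Averaging a functional equation along fibres is a standard regularity technique [9]; compare also [16]. Section 5 adapts deflation of singular solutions of polynomial systems [6]. Section 2 uses the shortest-relation argument of differential algebra and a gap argument in the style of [11].

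## 2. Theorem 3 implies Theorem 1 and Corollary 2

**Proof of Theorem 1.** Suppose that $f$ satisfies no ADE on any nonempty open set.

Consider case (a). Write the superposition as $v_j=g_j(a_j,b_j)$ for $1\le j\le N$, with $f=v_N$. Each of $a_j,b_j$ is a coordinate or an earlier $v_i$. Shrink $\Omega$ so that each map $(a_j,b_j)$ has constant rank. Take a maximal subset of $\{a_j,b_j\}$ with independent differentials, and complete it by coordinate functions to a submersion $\pi_j$ into $\mathbb R^2$. After further shrinking, $a_j$ and $b_j$ are $C^1$ functions of $\pi_j$. Let $X_j$ be the cross product of the gradients of the two components of $\pi_j$. It is a nowhere zero vector field annihilating $\pi_j$.

For open $V\subset\Omega$, let $\mathcal R_j(V)$ be the real algebra generated by $1$, the coordinates, and all $c\circ\pi_i$ with $i\le j$ and $c\in C(\pi_iV)$. By the chain rule, $v_j$ and its first derivatives lie in $\mathcal R_j$. Hence $d\pi_j$ and $X_j$ have coefficients in $\mathcal R_{j-1}$.

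Introduce indeterminates $T=(T_\alpha)_{\alpha\in\mathbb N^3}$, and write $P[f]$ for the result of substituting $T_\alpha=\partial^\alpha f$. We prove by induction:

$(C_j)$ *For every nonempty open $V$, if $P\in\mathcal R_j(V)[T]$ and $P[f]=0$, then $P=0$.*

Statement $(C_0)$ is our assumption, and $(C_N)$ is contradicted by $T_0-v_N$. So assume that $(C_{j-1})$ holds and $(C_j)$ fails. Choose a counterexample
$$P=\sum_{a=1}^r(c_a\circ\pi_j)B_a,\qquad B_a\in\mathcal R_{j-1}(V)[T],$$
with $r$ minimal over all $V$.

The identity $P[f]=0$ is a system (1) whose unknowns are the finitely many continuous functions of $\pi_1,\dots,\pi_j$ occurring in $P$. Some coefficient of $P$ is nonzero at some point. Shrink $V$ and choose the $U_i$ so small that this coefficient is nonzero at every point for all values of the unknowns in the $U_i$. Theorem 3 now gives a counterexample with the same $r$, nonzero at every point, in which all these functions are $C^1$.

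By minimality $B_1\neq0$. By $(C_{j-1})$ we may shrink $V$ so that $B_1[f]$ is nowhere zero. Put
$$\mathbf X=X_j+\sum_{i,\alpha}X_j^i\,T_{\alpha+e_i}\frac{\partial}{\partial T_\alpha},$$
where the first term acts on coefficients. Then $\mathbf X(c_a\circ\pi_j)=0$, $\mathbf XB_a\in\mathcal R_{j-1}(V)[T]$, and $(\mathbf XP)[f]=X_j(P[f])=0$. Therefore
$$B_1\mathbf XP-P\,\mathbf XB_1=\sum_{a=2}^r(c_a\circ\pi_j)(B_1\mathbf XB_a-B_a\mathbf XB_1)$$
vanishes at $f$. By minimality it is the zero polynomial. Thus $H=P/B_1$ satisfies $\mathbf XH=0$.

Suppose that $H$ depends on $T$, and let $k$ be the greatest order $|\alpha|$ on which it depends. The coefficients of the variables of order $k+1$ in $\mathbf XH$ are those of
$$\Big(\sum_iX_j^i\xi_i\Big)\Big(\sum_{|\alpha|=k}\frac{\partial H}{\partial T_\alpha}\xi^\alpha\Big).$$
This is a nonzero polynomial in $\xi$, a contradiction. So $H$ is independent of $T$. Substituting $f$ gives $H=0$, and hence $P=0$. This contradiction proves $(C_j)$.

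In case (b), work on $\Omega\times\mathbb R$. After shrinking, each step is an addition, has a constant input, or has the form $v_j=g_j(a_j)$ with $da_j$ nowhere zero. Take $\pi_j=(a_j,x_3)$ in the last case and $\pi_j=(x_1,x_3)$ otherwise. Every $X_j$ has third component zero. The same proof therefore works using only the $T_\alpha$ with $\alpha_3=0$. ∎

**Proof of Corollary 2.** An ADE for an analytic function extends throughout a connected domain. The assertion about the polylogarithm thus follows from Ostrowski's theorem quoted above.

Suppose that $f_*$ satisfies an ADE. Rewrite it as $P(x,(\vartheta^\alpha f_*)_\alpha)=0$, where $\vartheta_i=x_i\partial_i$, and choose $P$ of least degree in $T$. Then the power series $A_\alpha=(\partial P/\partial T_\alpha)(x,(\vartheta^\beta f_*)_\beta)$ are not all zero. Choose a monomial $x^\nu$ whose coefficients $A_{\alpha,\nu}$ in these series are not all zero.

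Put $m_n=n!\,(1,n,2^n)$. Substituting the first $n-1$ terms of $f_*$ into $P$ gives a polynomial of degree $O(d_{n-1})=o(d_n)$. By Taylor's formula at $f_*$, this polynomial equals
$$-\frac{x^{m_n}}{d_n!}\sum_\alpha A_\alpha m_n^\alpha+(\text{terms of degree at least }2d_n).$$
The coefficient of $x^{m_n+\nu}$ gives $\sum_\alpha A_{\alpha,\nu}m_n^\alpha=0$ for all large $n$. This is impossible, because the sequences $m_n^\alpha=(n!)^{|\alpha|}n^{\alpha_2}2^{n\alpha_3}$ have pairwise different orders of growth.

Finally, the real entire functions satisfying an ADE of order and degree at most $m$ form a closed set under locally uniform convergence, as one sees by normalizing the coefficients. This set omits the dense set of functions $p+\varepsilon f_*$ with $p$ a polynomial and $\varepsilon\ne0$. The residual assertion follows. ∎

## 3. Preparations for Theorem 3

We may shrink $\Omega$ freely, and we assume all $n_j\ge1$.

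### 3.1. Shared variables

Let $X_j$ be a continuous vector field spanning $\ker d\pi_j$. If $X_j$ and $X_k$ are parallel on an open set, then locally $\pi_j$ and $\pi_k$ differ by a $C^1$ diffeomorphism, and we merge their unknowns. We may therefore assume that the $X_j$ are pairwise independent everywhere. We may also assume that each triple is dependent everywhere or nowhere.

Call $j\ne k$ *linked* if some $C^1$ submersion $t:\Omega\to\mathbb R$ satisfies $X_jt=X_kt=0$. After shrinking, unlinked pairs have no such $t$ on any nonempty open subset. Choose one $t$ for each plane field $\ker dt$ that occurs, and call it a *shared variable*. Put $J_t=\{j:X_jt\equiv0\}$. The assumption on triples gives:

* If $j\notin J_t$, then $X_jt$ is nowhere zero.
* Distinct shared variables $t,t'$ have everywhere independent differentials, and $|J_t\cap J_{t'}|\le1$.

After shrinking, for $j\in J_t$ the variable $t$ is a $C^1$ function of $\pi_j$ and is part of a $C^1$ chart $(t,y_j)$ on $\pi_j(\Omega)$. We suppress the dependence of this chart on $t$, and also regard $y_j$ as a function on $\Omega$.

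Let $\theta_{jk}(z)$ be the line in $\mathbb R^2$ spanned by $d\pi_j(X_k(z))$.

**Lemma 4.** *If $j,k$ are unlinked, then for residual $u\in\pi_j(\Omega)$ the map $\theta_{jk}$ is nonconstant on every arc of $\pi_j^{-1}(u)$.*

*Proof.* Suppose that $\theta_{jk}$ is a function of $\pi_j$ on some open set. Locally write $\pi_k=(a,b)$ with $X_ja\neq0$. A level surface $S$ of $a$ is mapped locally diffeomorphically by $\pi_j$. Put $h=b\circ(\pi_j|_S)^{-1}$. Then $dh$ annihilates $\theta_{jk}$ at points of $S$, and hence at all nearby points. Thus $h\circ\pi_j$ links $j$ and $k$ locally, a contradiction.

It follows that, for each open $V$, the set of $u$ for which $\theta_{jk}$ is nonconstant on $V\cap\pi_j^{-1}(u)$ is open and dense in $\pi_j(V)$. Let $V$ run through a countable base. ∎

### 3.2. Nondegeneracy

Write $\Lambda_j(z)$ for the matrix $\partial Q/\partial Y_j$ evaluated at the solution.

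**Lemma 5.** *It suffices to prove Theorem 3 under the following assumption: for each $j$ and residual $u$, no nonzero vector is annihilated by $\Lambda_j(z)$ for all $z$ in an arc of $\pi_j^{-1}(u)$.*

*Proof.* We treat the indices in turn. Write $Q=q(Y_j)B$, where $q$ is a matrix of polynomials with constant coefficients and the column $B$ does not involve $Y_j$. Let $b(z)$ be the value of $B$ at the solution.

For nonempty open $V$, let $r(V)$ be the largest dimension of the span of $b$ on a set $V\cap\pi_j^{-1}(u)$. Shrink $\Omega$ to minimize this number, with value $r$. For every $V$, the span then has dimension $r$ for an open dense set of $u\in\pi_j(V)$.

Permute coordinates and restrict to the preimage of a small open set. We can then split $b=(b',b'')$ with $b'\in\mathbb R^r$ and
$$b''(z)=C(\pi_jz)\,b'(z),$$
where $C$ is continuous. For residual $u$, the vectors $b'$ span $\mathbb R^r$ on every arc of the fibre. With the corresponding splitting of $q$, we have $q'(f_j)+q''(f_j)C=0$.

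Shrink the domain of $(f_j,C)$ so that the real Zariski closure $Z$ of its image is minimal. Then $Z$ is irreducible. Some point $p$ of the image is a nonsingular point of $Z$ at which the projection $(Y_j,C)\mapsto C$ has maximal rank; see [2, §3.3] for nonsingular points. Choose components $Y_j^i$ that form coordinates on the fibre of this projection near $p$. By the constant rank theorem, we can locally replace $f_j$ by a continuous map into $U_j$ for which $(f_j,C)$ still lies in $Z$ and these components have the constant values $p^i$.

The new unknown with index $j$ is $(Y_j,C)$. The new system consists of $B''-CB'=0$, generators of the ideal of $Z$, and the equations $Y_j^i=p^i$. It implies the old system. If its linearization annihilates $(\delta Y_j,\delta C)$ along an arc on which $b'$ spans, then $\delta C=0$, and consequently $\delta Y_j=0$.

For $k\ne j$, the old matrix $\Lambda_k$ equals $q''(f_j^{\rm old})\,\partial(B''-CB')/\partial Y_k$. Hence the property is preserved for the indices already treated. ∎

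A subset $Z$ of a fibre of $\pi_j$ is **$p$-determining** if, for each $w\neq0$ and each set $\Xi$ of at most $p$ lines, some $z\in Z$ satisfies
$$\Lambda_j(z)w\ne0,\qquad \theta_{jk}(z)\notin\Xi\ \text{ for all $k\neq j$ unlinked to $j$}.$$
*Determining* means $1$-determining. By Lemmas 4 and 5, for residual $u$ every nonempty open subset of the fibre is $2$-determining. We call such $u$ *generic*.

The spaces of unit vectors and of lines are compact. This gives the following principle, which we use repeatedly.

**Stability.** A $p$-determining set contains a finite one. The finite set remains $p$-determining if its points move slightly to a common fibre, or if $\Lambda_j$ changes slightly. Thus, for open $W$, the condition that $W\cap\pi_j^{-1}(u)$ be $p$-determining is open in $u$. If this condition holds on a compact set and $W$ is a directed union of open sets, then one member of the union suffices.

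## 4. A compact domain that controls itself

Consider relatively compact open sets $\Omega_0\subset\Omega$ and $O_j\subset\pi_j(\Omega)$. For each shared variable, let $I_t$ be a finite union of bounded open intervals with disjoint closures. Put
$$D_j=\{u\in O_j:\ t(u)\in I_t\text{ whenever }j\in J_t\},\qquad K_j=\overline{D_j},\qquad A=\Omega_0\cap\bigcap_j\pi_j^{-1}(D_j),$$
$$Z_j(u)=\{z\in\Omega_0\cap\pi_j^{-1}(u):\ \pi_kz\in O_k\text{ for }k\ne j,\ \ t(z)\in I_t\text{ whenever }j\notin J_t\}.$$
We have $Z_j(u)\subset A$ for $u\in D_j$, and $Z_j(u)\subset\overline A$ for $u\in K_j$. These data form a **core** if $A\ne\emptyset$ and $Z_j(u)$ is determining for every $j$ and every $u\in K_j$. It is essential that boundary points are included.

**Proposition 6.** *A core exists.*

We build it from patches. An *ordinary patch* is a compact set $P_j\subset\pi_j(\Omega)$, for one index $j$. A *$t$-patch* with index set $J'\subset J_t$ is a family of compact sets $P_j=I\times E_j$, $j\in J'$, in the charts $(t,y_j)$. Here $I$ is a common nondegenerate interval.

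Fix a set $J$ of indices, an open set $V$, and open sets $O=(O_k)_{k\in J}$. A patch with indices in $J$ is *supported by $O$* if, for each of its indices $j$ and each $u\in P_j$, there is a determining subset of $V\cap\pi_j^{-1}(u)$ whose points satisfy, for every $k\in J\setminus\{j\}$,
$$\pi_kz\in O_k,\qquad\text{or, for a $t$-patch,}\qquad k\in J'\text{ and }y_k(z)\in\operatorname{int}E_k.$$
A $t$-patch is *self-supported in $V$* if this holds with $J=J'$ and all $O_k$ empty.

**Lemma 7.** *Let $\emptyset\neq J'\subset J_t$. All patches in this lemma have index set $J'$.*

(a) *For every nonempty open $V$ there are a patch self-supported in $V$ and a point $z\in V$ with $\pi_jz\in\operatorname{int}P_j$ for all $j\in J'$.*

(b) *Let $(I\times E_j)_j$ be self-supported in $V$, and let $c\in I$. Let $W\subset V$ be open, with $W\cap\{t=c\}$ dense in $V\cap\{t=c\}$. Then for each $j$ the interiors of patches self-supported in $W$ cover a dense subset of $\{c\}\times\operatorname{int}E_j$.*

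*Proof.* Given open sets $H_j\subset\mathbb R$ and a level $c$, put
$$S_j(y)=\{z\in V\cap\pi_j^{-1}(c,y):\ y_k(z)\in H_k\text{ for }k\in J'\setminus\{j\}\}.$$

In (b), start with $H_j=\operatorname{int}E_j$. Then $S_j(y)$ is determining for $y\in\overline{H_j}$.

In (a), put $W=V$. By the Kuratowski–Ulam theorem, choose $c\in t(V)$ such that generic points are dense in the level $t=c$ of each $\pi_j(\Omega)$, $j\in J'$. Take a closed $C^1$ disc $\Sigma\subset V\cap\{t=c\}$, and let $H_j$ be the image of its interior under $y_j$. Then $S_j(y)\ne\emptyset$ for $y\in\overline{H_j}$. Indeed, the fibre either meets the interior of $\Sigma$, or is tangent to its boundary at a point where the other fibres, being transverse, enter the interior.

Now treat the indices successively. The set $H_j'$ of $y\in H_j$ for which $S_j(y)\cap W$ is determining is open and dense in $H_j$. In (a), density follows from genericity. In (b), take a finite determining set and small neighbourhoods of its points in the level surface. A dense open set of nearby fibres meets $W$ in every one of these neighbourhoods.

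Replace $H_j$ by a sufficiently large relatively compact open subset of $H'_j$. For $i\ne j$, the function $y_j$ is a local coordinate along the fibres of $\pi_i$. By stability and compactness, the sets $S_i(y)$, $y\in\overline{H_i}$, retain whichever of the following properties they had: being nonempty, being determining, and having determining intersection with $W$.

When all indices have been treated, the sets $I'\times\overline{H_j}$ form a patch self-supported in $W$ for a short interval $I'$ around $c$. Any point of $S_j(y)$ with $y\in H_j$ proves (a). For (b), the new $H_j$ can be made to contain any prescribed point of $H'_j$. ∎

For a finite family $\mathcal P$ of patches, let $\mathcal P^\circ_j$ be the union of the interiors of its sets with index $j$. Say that $\mathcal P$ is *closed over $O$*, for $(J,V)$, if each of its patches is supported by $O\cup\mathcal P^\circ$. Let $\widehat O$ be the union of $O$ and all $\mathcal P^\circ$ with $\mathcal P$ closed over $O$.

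Finite unions of closed families are closed. By stability, a family closed over $\widehat O$ needs only finitely many of the families defining $\widehat O$. It is therefore contained in a family closed over $O$. In particular, $\widehat{\widehat O}=\widehat O$.

**Lemma 8.** *For every nonempty $J$ and nonempty open $V$, there are a family $\mathcal P$ closed over $\emptyset$ and a point $z\in V$ with $\pi_jz\in\mathcal P_j^\circ$ for all $j\in J$.*

*Proof.* We use induction on $|J|$. If $|J|=1$, take a small closed disc around a generic point. If $J\subset J_t$ for some $t$, use Lemma 7(a). Assume neither case holds.

*Step 1: reduction to one equivalence class.* Consider the equivalence relation on $V$ generated by lying in a common fibre of some $\pi_j$, $j\in J$. We claim that some class has interior.

For distinct $j,k\in J$, let $\gamma$ be a short arc of a $\pi_k$-fibre through a point $z$. The surface $S=V\cap\pi_j^{-1}(\pi_j\gamma)$ lies in one class. If $j,k$ are unlinked, Lemma 4 lets us choose $z$ so that $X_k$ is transverse to $S$ at another point of the $\pi_j$-fibre of $z$. If they are linked by $t$, then $X_i$ is transverse to $S$ for $i\in J\setminus J_t$. In either case some $\pi_i(S)$, $i\in J$, has interior, which proves the claim.

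Since the $\pi_j$ are open maps, a class with interior is open. Replace $V$ by such a class.

*Step 2: a ball controlled by any dense open sets.* Let $G_k$ consist of the $u\in\pi_k(V)$ with these properties:

* $V\cap\pi_k^{-1}(u)$ is $2$-determining;
* whenever $k\in J_t$, the point $u$ is interior to a $t$-patch with index set $J\cap J_t$ that is self-supported in $V$.

By Lemma 7(a), $G_k$ is open and dense. Put $V'=V\cap\bigcap_{k\in J}\pi_k^{-1}(G_k)$. Choose a small open ball $B$, with closure in $V$, around a point of $V'$ whose projections are all generic. Then $V'\cap\pi_j^{-1}(u)$ is determining for all $j\in J$ and $u\in\pi_j(\overline B)$. We claim:

$(*)$ *If each $O_k$ is open and dense in $\pi_k(V)$, then the ordinary patches $\pi_j(\overline B)$ are supported by $\widehat O$.*

Let $k\ne j$, and let $\gamma$ be the $\pi_k$-image of a short arc of a $\pi_j$-fibre in $V'$. It suffices to show that $\widehat O_k\cap\gamma$ is dense in $\gamma$. The points of a finite determining set can then be moved along their fibre to meet all the required conditions.

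If $j,k$ are linked by $t$, apply Lemma 7(b) with $W=V\cap\bigcap_{i\in J\setminus J_t}\pi_i^{-1}(O_i)$. This set is dense in every level of $t$, because those $\pi_i$ are local diffeomorphisms on the levels.

Suppose that $j,k$ are unlinked, and let $v\in\gamma$. From the $2$-determining set $V\cap\pi_k^{-1}(v)$, discard the points at which $\theta_{ki}=T_v\gamma$ for some $i$ unlinked to $k$. The remainder is determining. If $i$ is linked to $k$ by $t$, then $j\notin J_t$, so again $\theta_{ki}\neq T_v\gamma$. Thus every $\pi_i$, $i\ne k$, is a local diffeomorphism on the surface $\pi_k^{-1}(\gamma)$ at the remaining points. Near those points, $\bigcap_{i\in J\setminus\{k\}}\pi_i^{-1}(O_i)$ is open and dense in the surface. It therefore contains a determining set over each $v'$ in a dense subset of $\gamma$ near $v$. A small closed disc about such a $v'$ is supported by $O$. This proves $(*)$.

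*Step 3: the ball controls dense open sets.* Put $O^0_j=\pi_j(B)$ and $O=\widehat{O^0}$. Let $W$ be the interior of the closure, in $V$, of
$$\{z\in V:\pi_jz\in O_j\text{ for all }j\in J\}.$$
It contains $B$.

Fix $i\in J$. Every nonempty open subset of $V\cap\pi_i^{-1}(\pi_iW)$ contains a nonempty open $V''$ with $\pi_i(V'')\subset O_i$. Apply the induction hypothesis to $(J\setminus\{i\},V'')$. The resulting family is closed over $O$ for $(J,V)$. Since $\widehat O=O$, some point of $V''$ has all its projections in $O$. Hence $V\cap\pi_i^{-1}(\pi_iW)=W$. By Step 1, $W=V$, so each $O_j$ is dense in $\pi_j(V)$.

By $(*)$, the patches $\pi_j(\overline B)$ are supported by $\widehat{O^0}$. They therefore belong to a finite family closed over $O^0$. Their interiors contain $O^0$, so this family is closed over $\emptyset$. ∎

**Proof of Proposition 6.** Apply Lemma 8 to all indices and $V=\Omega$, and put $O_j=\mathcal P_j^\circ$. Let $\Sigma_t$ be the finite set of endpoints of the intervals of the $t$-patches in $\mathcal P$. A finite determining set in a $\pi_j$-fibre can be moved slightly so that $t\notin\Sigma_t$ on it whenever $j\notin J_t$. Take $\Omega_0$ sufficiently large, and take $I_t$ sufficiently large with closure disjoint from $\Sigma_t$. Away from the levels in $\Sigma_t$, the second alternative in the definition of support implies $\pi_kz\in O_k$. Stability now shows that we have a core. ∎

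## 5. The freedom due to shared variables

From now on $\Omega_0$ and the $O_j$ are fixed, and only the $I_t$ will shrink. For $c\in\overline{I_t}$ and $j\in J_t$, define the slices $D_j^c\subset K_j$ and $A^c\subset\overline A$ by replacing the condition $t\in I_t$ by $t=c$. If $u\in D_j^c$, then $Z_j(u)\subset A^c$. If $u\in K_j$, $t(u)=c$ and $k\in J_t\setminus\{j\}$, then $\pi_kZ_j(u)\subset D_k^c$.

The components of the sets $\overline{I_t}$ divide $\overline A$ and each $K_j$ into finitely many disjoint compact *pieces*. We allow the system to depend on the piece of $\overline A$, and $n_j$ to depend on the piece of $K_j$. Each component of $\overline{I_t}$ will have its own parameter vector $s_t\in\mathbb R^{r_t}$, with its own $r_t\ge0$. We suppress these dependences. We say that $s_t$ *belongs to $j$* if $j\in J_t$.

Let $\mathcal T$ be a set of shared variables. A **model for $\mathcal T$** consists of a core, a system $Q$ of the form (1), and maps $F_j(u,s)$ satisfying (M1)–(M3) below. Here $u\in K_j$, and $s=(s_t)_{t\in\mathcal T}$ ranges over a complex polydisc about $0$. Each $F_j$ is continuous, holomorphic in $s$, real for real $s$, and depends only on the parameters belonging to $j$. Write $\Lambda_j(z,s)$ for $\partial Q/\partial Y_j$ evaluated at $F$.

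**(M1)** For every $s$, $F(\cdot,s)$ solves $Q=0$ on $\overline A$. The system of Section 3 is a subsystem in some of the unknowns, and the corresponding components of $F_j(\cdot,0)$ equal $f_j$.

**(M2)** All sets $Z_j(u)$, $u\in K_j$, are determining for $\Lambda_j(\cdot,0)$.

To state the last condition, fix a shared variable $t$. Write $s=(s_t,s')$, where $s_t$ is absent if $t\notin\mathcal T$, and fix a small polydisc $\Pi$ for $s'$. Let $\mathcal B^c$ be the real Banach space of tuples $G=(G_j)_{j\in J_t}$ of bounded continuous maps $D_j^c\to H^\infty(\Pi)^{n_j}$, where $G_j(u,s')$ is real for real $s'$ and depends only on parameters belonging to $j$. For small real $s_t$, put
$$L^{c,s_t}G(z,s')=\sum_{j\in J_t}\Lambda_j(z,s_t,s')\,G_j(\pi_jz,s'),\qquad z\in A^c.$$
Let $N_t^{c,s_t}$ be its kernel in $\mathcal B^c$. We omit $s_t$ when it is zero. Differentiating (M1) shows that the columns of $\partial F/\partial s_t$ lie in this kernel.

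**(M3)** For $t\in\mathcal T$ and $c\in\overline{I_t}$, the columns of $\partial F/\partial s_t$ at $s_t=0$ form a basis of $N_t^c$.

Proposition 6 gives a model for $\mathcal T=\emptyset$. Our aim is a model for the set of all shared variables.

### 5.1. Linear theory on a level surface

A *point evaluation* sends $G$ to one component of $G_j((c,y),s')$, for fixed $y$ and fixed real $s'$. If it is defined at one level $c$, it is defined at all nearby levels.

**Lemma 9.** *Assume (M1) and (M2), and let $\Pi$ and $s_t$ be sufficiently small.*

(a) *Suppose that $G_j(\cdot,s')\in L^\infty(D_j^c)$ is given for each real $s'$ in some neighbourhood of $0$ in $\Pi$, and depends only on parameters belonging to $j$. If $L^{c,s_t}G=0$ almost everywhere for each such $s'$, then $G$ agrees almost everywhere with a unique element of $N_t^{c,s_t}$. That element is determined by $G(\cdot,0)$.*

(b) *$N_t^{c_0}$ is finite-dimensional. Let $\ell$ be a finite list of point evaluations that is injective on it. For $c$ near $c_0$, the operators $(L^c,\ell)$ have uniformly bounded left inverses $M^c$. These preserve uniform continuity jointly in the level and the point.*

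(c) *$\dim N_t^{c,s_t}\le\dim N_t^{c_0}$ for $(c,s_t)$ near $(c_0,0)$.*

*Proof.* Fix $j\in J_t$, and set to zero the parameters not belonging to $j$. For $u$ near a given point of $K_j$, choose finitely many short arcs $z_a(u,\xi)\in Z_j(u)$, of class $C^1$ in $(u,\xi)$, near a finite determining set. Let $\chi\ge0$ be a nonzero bump function. The matrix
$$\sum_a\int\chi(\xi)\,\Lambda_j(z_a,0)^{\mathsf T}\Lambda_j(z_a,s)\,d\xi$$
is invertible for small complex $s$. Multiply the definition of $L^{c,s_t}G$ by $\chi\Lambda_j(z_a,0)^{\mathsf T}$, integrate, sum, and solve for $G_j(u,s')$.

For $k\in J_t\setminus\{j\}$, no parameter in $s'$ belongs to both $j$ and $k$. So only $G_k(\cdot,0)$ occurs. Moreover, $y_k$ is a coordinate on each arc. Changing variables and using a partition of unity on $K_j$, we obtain
$$G_j(u,s')=(M_0L^{c,s_t}G)_j(u,s')+\sum_{k\in J_t\setminus\{j\}}\int\kappa_{jk}(u,y,s)\,G_k\big((c,y),0\big)\,dy. \tag{2}$$
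Here $M_0$ is a bounded averaging operator that preserves joint uniform continuity. The kernels are continuous, holomorphic in $s$, and compactly supported in the slices. For $c$ near $c_0$, their $y$-supports lie in fixed compact subsets of the slices.

In (a), Fubini's theorem gives (2) almost everywhere, with first term zero. Its right side defines an element of $\mathcal B^c$. This element lies in the kernel by continuity and the identity theorem. This proves (a), and shows that the kernel does not change when $\Pi$ shrinks.

For (b), put $s_t=0$ and $L=L^c$. Approximate the kernels uniformly by step functions of $y$. The integral operator in (2) becomes an operator of norm less than $1/2$ plus one of finite rank. A Neumann series gives
$$G=M_1LG+E\mu G,$$
where $\mu:\mathcal B^c\to\mathbb R^q$ is a list of integrals and $E:\mathbb R^q\to\mathcal B^c$. All these operators are uniformly bounded and preserve joint uniform continuity. In particular, the kernel is finite-dimensional.

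The vector $x=\mu G$ satisfies
$$(L,\ell)Ex=(L,\ell)G-(L,\ell)M_1LG,\qquad x-\mu Ex=\mu M_1LG.$$
At $c_0$ the left sides are jointly injective in $x$: if both vanish, then $Ex=0$, and so $x=0$. Choose $q$ scalar evaluations of the left sides that give an invertible matrix. This matrix is continuous in $c$. Solving for $x$ gives the required left inverse.

For (c), take $\ell$ with exactly $\dim N_t^{c_0}$ entries. The uniform bound in (b) survives the small norm perturbation from $L^c$ to $L^{c,s_t}$. ∎

**Lemma 10.** *Take a model for $\mathcal T$, a shared variable $\tau\notin\mathcal T$, and a dense open set $T\subset I_\tau$. Replacing $I_\tau$ by a sufficiently large finite union of intervals with closure in $T$ gives another model for $\mathcal T$.*

*Proof.* Exhaust $T$ by such unions $I_\tau^m$. For $j\in J_\tau$ the sets $Z_j(u)$ are unchanged. For $j\notin J_\tau$, the function $\tau$ is a local coordinate along $\pi_j$-fibres. Stability therefore gives a core satisfying (M2) for all large $m$. We can use the same formula (2) for the original core and all of these cores.

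Fix $t\in\mathcal T$ and $c\in\overline{I_t}$, and let $N_m$ be the kernel on the $m$-th core. The slice $D_j^c$ changes only if $j\in J_t\cap J_\tau$, and there is at most one such $j$. Formula (2) expresses its component in terms of the others, and extends it continuously to the original slice. Thus the $N_m$ form a decreasing sequence of finite-dimensional subspaces of the original $\mathcal B^c$.

Their intersection is $N_t^c$, because $\tau^{-1}(T)$ is dense in $A^c$. Hence $N_m=N_t^c$ for large $m$. By Lemma 9(c), the same $m$ works at nearby levels. Compactness of the $\overline{I_t}$ gives one $m$ for all $t$ and $c$. ∎

### 5.2. Adding a shared variable

**Proposition 11.** *There is a model for the set of all shared variables.*

*Proof.* Given a model for $\mathcal T$ and $\tau\notin\mathcal T$, we construct one for $\mathcal T\cup\{\tau\}$. Until Step 4, the spaces $\mathcal B^c$ refer to $\tau$. A *section* over an open interval $I\subset I_\tau$ is a family of elements of $\mathcal B^c$, $c\in I$, that is uniformly continuous on the sets $D_j\cap\tau^{-1}(I)$. Sections form a Banach space. With $F_k$ held fixed for $k\notin J_\tau$, the system $Q$ defines a polynomial map on this space.

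*Step 1: a lift of minimal defect.* Let $\mathbb A$ be a finite-dimensional commutative local real algebra with maximal ideal $\mathfrak m$ and residue field $\mathbb R$. A *lift* over $I$ is an $\mathbb A$-valued section $Y$ such that $Q(Y)=0$ and $Y_j\equiv F_j\pmod{\mathfrak m}$ for $j\in J_\tau$.

Expanded in a basis of $\mathbb A$, a lift is a solution of a larger real polynomial system. Determining sets remain determining for this system. For $j\in J_\tau$, apply the old matrix $\Lambda_j$ to the first nonzero term of a vector in the $\mathfrak m$-adic filtration. For $j\notin J_\tau$, reduce modulo $\mathfrak m$. Hence Lemma 9, which is local in $c$, applies to lifts.

Let $N^c$ be the kernel of $L=Q'(Y)$ on $\mathcal B^c\otimes\mathbb A$. It contains
$$S^c=\{DY^c:\ D\in\operatorname{Der}_{\mathbb R}\mathbb A\}.$$
Call $\dim N^c-\dim S^c$ the *defect*.

Fix an arbitrary open interval $I_0\subset I_\tau$. Among all algebras, all lifts over subintervals $I\subset I_0$, and all $c\in I$, choose one with least defect $e$. The function $\dim N^c$ is upper semicontinuous, and $\dim S^c$ is lower semicontinuous. By minimality, both are constant after shrinking $I$.

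Shrinking again, choose point evaluations $\ell=(\ell_1,\ell_2)$, where $\ell_2$ has $e$ entries, such that $\ell_1$ is bijective on $S^c$ and $\ell$ is bijective on $N^c$ for all $c\in I$. We may assume that the left inverse $M$ of $(L,\ell)$ from Lemma 9 exists over $I$.

*Step 2: the remaining directions are unobstructed.* We construct a formal series $Y(\sigma)$ in $\sigma=(\sigma_1,\dots,\sigma_e)$, with sections as coefficients and $Y(0)=Y$, such that
$$Q(Y(\sigma))=0,\qquad \ell_1Y(\sigma)=\ell_1Y,\qquad \ell_2Y(\sigma)=\ell_2Y+\sigma. \tag{3}$$
If $e=0$ there is nothing to do. Otherwise, bijectivity of $\ell$ on $N^c$ gives the linear terms, and $M$ shows that they are sections.

Suppose that a polynomial $Y(\sigma)$ of degree less than $m$ solves (3) modulo $(\sigma)^m$, where $m\ge2$. It is a lift with values in $\mathbb A'=\mathbb A[\sigma]/(\sigma)^m$. Its defect at every $c\in I$ is therefore at least $e$.

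Fix $c$, and let $G$ lie in the kernel of its linearization. The algebra $\mathbb A'$ has derivations $\sigma^\alpha D$ with $D\in\operatorname{Der}\mathbb A$. Subtracting their values on $Y(\sigma)$, degree by degree, we can arrange that $\ell_1G=0$. It also has derivations $\sigma^\alpha\partial_i$ with $|\alpha|\ge1$. By (3), subtracting their values makes $\ell_2G$ constant in $\sigma$ without changing $\ell_1G$.

A kernel element normalized in this way is determined by $\ell_2G\in\mathbb R^e$. This follows by applying the injectivity of $(L,\ell)$ to the lowest-degree term of a difference. Since the defect is at least $e$, every value in $\mathbb R^e$ occurs. Thus there are polynomials $G^i$ of degree less than $m$ with
$$Q'(Y(\sigma))G^i\equiv0\pmod{(\sigma)^m},\qquad \ell G^i=(0,\mathbf e_i),$$
where the $\mathbf e_i$ are the standard basis vectors.

Let $R$ be the homogeneous part of degree $m$ of $Q(Y(\sigma))$, and put $H_i=G^i-\partial_iY(\sigma)$. Differentiation gives
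$$Q'(Y(\sigma))H_i\equiv-\partial_iR\pmod{(\sigma)^m},\qquad\ell H_i=0.$$
By injectivity, $H_i$ is homogeneous of degree $m-1$, and $LH_i=-\partial_iR$. Euler's identity shows that $H=\frac1m\sum_i\sigma_iH_i$ satisfies $LH=-R$ and $\ell H=0$. This holds at every level, so $H=M(-R,0)$ has sections as coefficients. Then $Y(\sigma)+H$ solves (3) modulo $(\sigma)^{m+1}$.

*Step 3: convergence.* The formal series $W=Y(\sigma)-Y$ solves
$$M\big(Q(Y+W),\ \ell W-(0,\sigma)\big)=0.$$
This is a polynomial equation in the Banach space of sections, and its $W$-derivative at the origin is the identity. The analytic implicit function theorem gives a convergent solution. The formal solution is unique, so $Y(\sigma)$ converges.

After shrinking $I$, choose derivations $D_a$ such that the $D_aY^c$ form a basis of $S^c$ for all $c\in I$. Put $s_\tau=(\beta,\sigma)$ and
$$F_j^{\rm new}=\exp\Big(\sum_a\beta_aD_a\Big)Y_j(\sigma)\quad(j\in J_\tau),\qquad F_k^{\rm new}=F_k\quad(k\notin J_\tau).$$
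The exponential is an algebra automorphism, so this is a family of solutions. Its $s_\tau$-derivatives at $s_\tau=0$ form a basis of $N^c$.

*Step 4: assembling the model.* Since $I_0$ was arbitrary, there is a disjoint family of such intervals $I$ whose union $T$ is dense in $I_\tau$. Apply Lemma 10. Only finitely many of the intervals are then used. On each of them take the system and family just constructed. Conditions (M1) and (M2) hold, as does (M3) for $\tau$.

Let $t\in\mathcal T$, and let $G$ belong to the new kernel $N_t^c$. Setting $s_\tau=0$ and reducing modulo $\mathfrak m$ gives an element of the old kernel. Subtract a combination of the columns of $\partial F^{\rm new}/\partial s_t$ to make that element zero. Then $G_k=0$ for all $k\in J_t\setminus J_\tau$, since neither operation affects these components. At most one component remains, and it vanishes by (2). The columns are independent because their reductions are. This proves (M3) for $t$. ∎

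## 6. Fixing the parameters

Take the model of Proposition 11. The equations are pointwise, so we may replace each $s_t$ by any small continuous function of $t$ and still have a solution. We use this freedom to make certain averages of the solution $C^1$.

For each $t$, choose functionals with values in $\mathbb R^{r_t}$ of the form
$$R_t^cG=\sum_{j\in J_t}\int\omega_{t,j}(c,y)\,G_j(c,y)\,dy.$$
The matrices $\omega_{t,j}$ are smooth in $(c,y)$ and compactly supported in the union of the slices $D_j^c$, $c\in\overline{I_t}$. We require that $R_t^c\,\partial_{s_t}F(\cdot,0)$ be within $1/4$ of the identity for every $c$. By (M3) and Lemma 9(a), the columns of $\partial_{s_t}F(\cdot,0)$ are independent on each level. So such functionals exist locally in $c$, and a partition of unity combines them.

**Proposition 12.** *There are $r>0$ and continuous maps $\tilde F_j(u,s)$, defined for $u\in K_j$ and real $s$ with all $|s_t|\le r$, and depending only on the parameters belonging to $j$, with the following properties. Here $\tilde\Lambda_j$ denotes $\partial Q/\partial Y_j$ at $\tilde F$.*

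**(P1)** *$\tilde F(\cdot,s)$ solves the system, and its original components take values in the sets $U_j$.*

**(P2)** *Each $Z_j(u)$, $u\in K_j$, is determining for $\tilde\Lambda_j(\cdot,s)$.*

**(P3)** *$R_t^c\tilde F(\cdot,s_t,0)=b_t(c)+s_t$, where $b_t\in C^1(\overline{I_t})$.*

**(P4)** *Fix $t,c,s_t$. For each $s'$ let $G_j(\cdot,s')\in L^\infty(D_j^c)$, $j\in J_t$, depend only on parameters belonging to $j$. Suppose that, for each $s'$,*
$$\sum_{j\in J_t}\tilde\Lambda_j(z,s_t,s')\,G_j(\pi_jz,s')=0\quad\text{a.e. on }A^c,$$
*and that $R_t^cG(\cdot,0)=0$. Then $G(\cdot,0)=0$.*

*Proof.* For small $a=(a_t)$ in $\mathcal E=\bigoplus_tC(\overline{I_t},\mathbb R^{r_t})$, put
$$F_j^a(u,s)=F_j\big(u,(s_t+a_t(t(u)))_t\big),\qquad\Phi(a)_t(c)=R_t^cF^a(\cdot,0).$$
The map $\Phi$ is $C^1$ near $0$ in $\mathcal E$. The diagonal blocks of $\Phi'(0)$ are invertible multiplication operators. Its off-diagonal blocks have the form
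$$a_{t'}\longmapsto\int\omega_{t,j}(c,y)\,\partial_{s_{t'}}F_j((c,y),0)\,a_{t'}(t'(c,y))\,dy.$$
Since $\partial_yt'\neq0$, a change of variable makes each of them an integral operator with continuous kernel. They are compact, so $\Phi'(0)$ is Fredholm.

The $C^1$ functions are dense in $\mathcal E$. Hence the range of $\Phi'(0)$ has a finite-dimensional complement $H$ consisting of $C^1$ functions. The map $(a,h)\mapsto\Phi(a)+h$ on $\mathcal E\times H$ is a submersion at $0$. The image of every neighbourhood of $0$ therefore contains a $C^1$ function. Thus there are arbitrarily small $a$ for which $b=\Phi(a)$ is $C^1$.

Fix a sufficiently small $r$, and then such an $a$ with $\|a\|<r/4$. The derivative of $s_t\mapsto R_t^cF^a(\cdot,s_t,0)$ is within $1/2$ of the identity for $|s_t|\le3r$. The inverse function theorem gives continuous maps $\psi_t(c,s_t)$, for $|s_t|\le r$, with $\psi_t(c,0)=0$ and
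$$R_t^cF^a\big(\cdot,\psi_t(c,s_t),0\big)=b_t(c)+s_t.$$
Each $\psi_t(c,\cdot)$ is a homeomorphism onto a set lying between the balls of radii $r/2$ and $2r$. Define
$$\tilde F_j(u,s)=F_j^a\big(u,(\psi_t(t(u),s_t))_t\big).$$
Properties (P1)–(P3) follow from the construction, the smallness of $r$, and stability.

For (P4), the derivation of (2) applies to $\tilde\Lambda$, with kernels continuous in the real parameters. It gives a version of $G$ that is jointly continuous in $(u,s')$ and satisfies the equation everywhere. Change back to the original parameters $a_{t'}+\psi_{t'}$. This gives a solution of the original linear equation, defined whenever all the original parameters other than $s_t$ have norm less than $r/4$. The original value of the remaining parameter is $s_t^*=a_t(c)+\psi_t(c,s_t)$.

By (M3), Lemma 9(c) and compactness, the columns of $\partial_{s_t}F$ span $N_t^{c,s_t^*}$ when $r$ is small. By Lemma 9(a), our solution is $\partial_{s_t}F\,w$ for some vector $w$. Since $\|a\|<r/4$, it follows that
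$$G(\cdot,0)=\partial_{s_t}F^a\big(\cdot,\psi_t(c,s_t),0\big)\,w.$$
Applying $R_t^c$ gives $w=0$. ∎

## 7. Differentiability

We drop the tildes. It remains to prove that $F_j(\cdot,0)$ is $C^1$ on $D_j$. Its original components will then solve (1) on the nonempty open set $A$.

### 7.1. Averaged increments

Fix positive numbers $h_n\to0$. A *$p$-dimensional probe* is a sequence of pairs of $C^1$ maps $\varphi_n,\varphi_n'$ on an open subset of $\mathbb R^p$ such that:

* both converge locally in $C^1$ to the same immersion $\varphi$;
* $v_n=(\varphi_n'-\varphi_n)/h_n$ converges locally uniformly to some $v$.

The prime here does not denote a derivative. Composition with a $C^1$ map preserves these conditions, provided the limit remains an immersion. All assertions about probes are local, and *weakly* means weak-$*$ in $L^\infty$ on compact sets.

**Lemma 13.** *Take a $p$-dimensional probe in $\mathbb R^p$, $p\geq1$, and uniformly bounded continuous functions $w_n$ on a set containing its images.*

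(a) *Suppose that $|w_n(x)-w_n(x')|\le\lambda_n|x-x'|+\delta_n$, where $\lambda_n\to\infty$ and $\delta_n>0$. Then $(w_n\circ\varphi_n'-w_n\circ\varphi_n)/(\lambda_nh_n+\delta_n)\to0$ weakly.*

(b) *Suppose that the $w_n$ are uniformly Lipschitz near the image of $\varphi$ and converge uniformly to $w$. Then $(w_n\circ\varphi_n'-w_n\circ\varphi_n)/h_n\to(dw\circ\varphi)v$ weakly.*

*Proof.* We may assume the functions are scalar. The quotients are locally bounded, so it suffices to test against a continuous $\chi$ with small support. For Lipschitz $g$,
$$\frac1{h_n}\int\chi\,(g\circ\varphi_n'-g\circ\varphi_n)=\int\nabla g\cdot\nu_n,\qquad \nu_n=\int_0^1\big((1-\xi)\varphi_n+\xi\varphi_n'\big)_*(\chi v_n)\,d\xi,$$
where the star denotes push-forward of densities. By change of variables, $\nu_n\to\varphi_*(\chi v)$ in $L^1$. This proves (b), since there $\nabla w_n\to\nabla w$ weakly.

For (a), truncate the function $\inf_{x'}(w_n(x')+\lambda_n|x-x'|)$. This gives uniformly bounded $\lambda_n$-Lipschitz functions $g_n$ on $\mathbb R^p$ with $|w_n-g_n|\le\delta_n$. Since $g_n/\lambda_n\to0$ uniformly, $\nabla g_n/\lambda_n\to0$ weakly. So $g_n$ contributes $o(\lambda_nh_n)$. The remainder contributes at most $\delta_n\|(\varphi_n')_*\chi-(\varphi_n)_*\chi\|_1=o(\delta_n)$. ∎

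### 7.2. The Lipschitz bound

For $\delta>0$, let $\lambda(\delta)\ge0$ be the least constant such that
$$|F_j(u,s)-F_j(u',s)|\le\lambda(\delta)|u-u'|+\delta$$
for all $j$, all $s$, and all $u,u'$ in a common piece of $K_j$. It is finite by uniform continuity. We claim that it stays bounded as $\delta\to0$.

Otherwise, choose $\delta_n\to0$ with $\lambda_n=\lambda(\delta_n)\to\infty$. By compactness, equality is attained at some $j,u_n,u_n',s_n$. Put
$$h_n=|u_n'-u_n|,\qquad\rho_n=\lambda_nh_n+\delta_n.$$
Then $h_n\to0$ and $h_n/\rho_n\to0$. Passing to a subsequence, assume that $j$ is fixed, $u_n\to u$, and $(u_n'-u_n)/h_n$ and $s_n$ converge. Set to zero the parameters in $s_n$ that do not belong to $j$.

For any probe in $K_k$ and any convergent sequence of parameters $\hat s_n$, the quotients
$$\rho_n^{-1}\big[F_k(\varphi_n',\hat s_n)-F_k(\varphi_n,\hat s_n)\big]$$
are locally bounded. Call their weak limit along a fixed free ultrafilter the *increment* of the probe.

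For a probe in $\overline A$, define $\Delta_k$ in the same way from its composition with $\pi_k$. Subtract the equations at $\varphi_n'$ and $\varphi_n$, and divide by $\rho_n$. The coefficients of $Q$ change by $O(h_n)=o(\rho_n)$. Hence, with $\hat s=\lim\hat s_n$,
$$\sum_k\Lambda_k(\varphi,\hat s)\,\Delta_k=0\quad\text{a.e.} \tag{4}$$

We show that increments vanish, in decreasing order of dimension.

**(i) Two-dimensional probes in $K_k$ have increment zero.** This is Lemma 13(a).

**(ii) Curves in a level.** Let $k\in J_t$. Consider a one-dimensional probe
$$\varphi_n=(c_n,\eta_n),\qquad\varphi_n'=(c_n',\eta_n')$$
in the chart $(t,y_k)$, with constants $c_n,c_n'\in\overline{I_t}$ and limit $(c,\eta)$ in $D_k^c$. Suppose that the parameters are $(\hat s_{n,t},0)$. We claim that its increment is zero.

For $i\in J_t$ and each fixed $s'$, let $G_i(y,s')$ be the weak limit, along the ultrafilter, of
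$$\rho_n^{-1}\big[F_i((c_n',y),\hat s_{n,t},s')-F_i((c_n,y),\hat s_{n,t},s')\big].$$
It belongs to $L^\infty(D_i^c)$. Every probe in $K_i$ of the displayed form, with these levels and parameters, has increment $G_i(\eta,s')$. Indeed, changing $c_n$ to $c_n'$ at fixed $\eta_n$ contributes this limit, by change of variables. Changing $\eta_n$ to $\eta_n'$ at the level $c_n'$ contributes zero, by Lemma 13(a) with $p=1$.

Near a point of $A^c$, choose a $C^1$ chart $(t,w_1,w_2)$ with $\partial_{w_1}y_i\ne0$ for all $i\in J_t$. Apply (4) to the probe $(c_n,w),(c_n',w)$. For $i\notin J_t$, its projection is a two-dimensional probe, so $\Delta_i=0$ by (i). For $i\in J_t$, we have $\Delta_i=G_i\circ\pi_i$. To see this, fix $s'$ and pass to a subsequence along which the finitely many limits involved are ordinary weak limits. Apply the preceding paragraph for each $w_2$, and use dominated convergence. Thus $G$ satisfies the linear equation in (P4).

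Subtract (P3) at the levels $c_n'$ and $c_n$, and divide by $\rho_n$. Both $b_t$ and the $\omega_{t,i}$ change by $O(h_n)$. Therefore $R_t^cG(\cdot,0)=0$. By (P4), $G(\cdot,0)=0$, which proves the claim.

**(iii) Transverse curves.** Consider a one-dimensional probe with parameters zero and limit $\varphi$ in $D_k$. Suppose that $\varphi$ is transverse to the levels of every $t$ with $k\in J_t$. We claim that its increment $\Delta$ is zero.

Fix $x_0$, and let $\Xi$ consist of the tangent line of $\varphi$ at $x_0$. By (P2), there are finitely many $z_a\in Z_k(\varphi(x_0))$ such that the $\Lambda_k(z_a,0)$ have no common kernel, and $\theta_{ki}(z_a)\notin\Xi$ for all $i$ unlinked to $k$. By transversality, the last condition also holds for linked $i$.

Near $z_a$, take a $C^1$ parametrization $\zeta$ with $\pi_k\zeta(u,\xi)=u$. Lift the probe to $\zeta(\varphi_n(x),\xi)$ and $\zeta(\varphi_n'(x),\xi)$. Its projection by each $\pi_i$, $i\ne k$, is locally a two-dimensional probe. By (i) and (4),
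$$\Lambda_k\big(\zeta(\varphi(x),\xi),0\big)\Delta(x)=0\quad\text{a.e.}$$
Using all the $z_a$ gives $\Delta=0$ almost everywhere near $x_0$.

**(iv) Points.** Let $\Delta$ be the increment of the extremal pairs $u_n,u_n'$, with parameters $s_n$. By construction, $|\Delta|=1$.

Near any $z\in Z_j(u)$, lift these pairs, as in (iii), to arcs $\zeta(u_n,\xi)$ and $\zeta(u_n',\xi)$ of $\pi_j$-fibres. For large $n$ the arcs lie in $\overline A$. Consider their projections by $\pi_k$, $k\neq j$.

* If $k$ is linked to $j$ by $t$, the projection is of type (ii). The only parameter belonging to $k$ that can be nonzero is $s_t$.
* If $k$ is unlinked to $j$, the projection is of type (iii). All parameters belonging to $k$ are zero.

Thus (4) and continuity give $\Lambda_j(z,\lim s_n)\Delta=0$ for every $z\in Z_j(u)$. By (P2), $\Delta=0$, a contradiction.

Hence $F_j(\cdot,s)$ is Lipschitz on each piece, uniformly in $s$.

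### 7.3. Continuity of the derivative

Fix $u\in D_j$ and $v\in\mathbb R^2$. Consider sequences $u_n,u_n'\to u$ and $h_n\to0$ with $(u_n'-u_n)/h_n\to v$. We claim that the ultrafilter limit of the bounded sequence
$$\frac{F_j(u_n',0)-F_j(u_n,0)}{h_n} \tag{5}$$
does not depend on the choice of these sequences.

Take two choices. Repeat (i)–(iv) for both, with $\rho_n=h_n$ and $s_n=0$, using the same charts and lifts. Corresponding probes have the same limits $(\varphi,v)$. Replace each increment by the difference of the two corresponding increments. The terms that previously tended to zero now have equal limits for the two choices, and so cancel:

* In (4), the additional term is $\partial_zQ\cdot v$.
* In (i), the increment is $(dF_k\circ\varphi)v$, by Lemma 13(b).
* In (ii), changing $\eta_n$ to $\eta_n'$ contributes $\partial_yF_i(c,\eta)\lim(\eta_n'-\eta_n)/h_n$, again by Lemma 13(b).
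* In (P3), the additional terms involve only $b_t'(c)$, $\partial_c\omega_{t,i}$, the values of $F$ on the level $c$, and $\lim(c_n'-c_n)/h_n$. Here we use that $b_t$ is $C^1$.

The differences therefore satisfy exactly the homogeneous relations used in (i)–(iv). Those steps show that they vanish, which proves the claim.

Applying the claim to subsequences shows that (5) converges, to a limit depending only on $(u,v)$. Taking $u_n=u$ shows that the partial derivatives of $F_j(\cdot,0)$ exist throughout $D_j$. Now let $u_n\to u$ be arbitrary. Choose $h_n$ so small that the difference quotient at $u_n$ is within $1/n$ of the partial derivative there. The claim shows that these partial derivatives converge to the one at $u$. Thus $F_j(\cdot,0)\in C^1(D_j)$.

This completes the proof of Theorem 3, and hence of Theorem 1 and Corollary 2. ∎

**Scope.** The proof does not treat Lipschitz constituents, or constituents of three or more variables. It also has no bearing on the algebraic form of Hilbert's problem, since algebraic functions satisfy ADEs.
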